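\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{On Fibrations of Calabi-Yau Manifolds\\ with Irregular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the irregularity $q$ of the general fibre can be for a fibration with a section on a Calabi-Yau manifold. If the base has dimension $b$, then either $q\le b$, or the general fibre is an abelian variety of dimension $b+1$. The same holds over any smooth base if the fibres have a reduced component in codimension one. With no assumption on singular fibres, we prove that a Calabi-Yau manifold of dimension at least $4$ has no abelian fibration over a curve. The value $q=b+1$ is attained by manifolds of Picard number $2$ which are fibred by Prym varieties and whose intermediate Jacobian is the Jacobian of any given curve of genus at least $3$.
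\end{abstract}

\section{Introduction}

Matsushita proved in \cite{mat1} that the general fibre of a fibration of a projective irreducible symplectic manifold has half the dimension of the manifold. Calabi-Yau manifolds have a much greater variety of fibrations. It is natural to ask whether any such restriction survives, at least when the fibres are abelian varieties.

Calabi-Yau threefolds can be fibred by abelian surfaces \cite{schoen,oguiso,gp}. Sacc\`a \cite{sacca} obtained Calabi-Yau manifolds of dimension $2d-1$ with abelian fibres of dimension $d$ from linear systems on Enriques surfaces. Calabi-Yau varieties of a given dimension with an abelian fibration are birationally bounded \cite{efgms}. We know of no earlier bound for the dimension of the fibres, even one which excludes a fourfold fibred by abelian threefolds.

Let $f:X\to B$ be a fibration of a Calabi-Yau manifold with general fibre $F$. Our aim is the inequality
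\begin{equation}
h^1(F,\OO_F)\le \dim B+1. \label{main}
\end{equation}
For abelian fibres it reads
\begin{equation}
2\dim F\le \dim X+1. \label{ab}
\end{equation}
We prove (\ref{main}) in each of the following cases:

\begin{itemize}
\item $f$ has a section;
\item $B$ is smooth and every prime divisor of $B$ is dominated by a component of multiplicity one of its preimage;
\item $B$ is a curve and $F$ is an abelian variety.
\end{itemize}

In particular, (\ref{ab}) always holds when $\dim X\le5$. We do not know whether (\ref{main}) holds for all fibrations. It fails if $X$ is allowed to have canonical singularities (Example \ref{sing}).

The main step is to show that the exterior powers of $R^1f_*\OO_X$ split off the higher direct images of $\OO_X$, including at the singular fibres. For Lagrangian fibrations over a smooth base, the corresponding statement $R^if_*\OO_X\cong\Omega^i_B$ is due to Matsushita \cite{mat2}. Like his proof, ours uses the theorems of Koll\'ar \cite{kol1,kol2}.
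\bigskip

Section 2 fixes notation and collects known results. In section 3 we extend vertical vector fields and forms across singular fibres, and in section 4 we deduce the splitting. Section 5 contains the proof of (\ref{main}) in the first two cases and the complete list of the numerical invariants which occur. Section 6 treats multiple fibres over $\PP^1$. In section 7 we construct the fibrations by Prym varieties.

\section{Notations and standard results}

All varieties are defined over $\CC$. A {\em Calabi-Yau manifold} is a simply connected smooth projective variety $X$ with trivial canonical bundle such that $H^i(X,\OO_X)=0$ for $0<i<\dim X$.

In sections 2--4, $X$ is any smooth projective variety of dimension $n$ with a nowhere vanishing holomorphic $n$-form $\Omega$. We fix a K\"ahler form $\kappa$ on $X$ representing an ample class. A {\em fibration} is a surjective morphism $f:X\to B$ with connected fibres onto a normal projective variety of dimension $b$, where $0<b<n$. Its general fibre $F$ has trivial canonical bundle. We call $f$ {\em abelian} if $F$ is an abelian variety. We put
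\[ d=n-b,\qquad q=h^1(F,\OO_F),\qquad R^i=R^if_*\OO_X,\qquad N=R^1 . \]

Suppose $B$ is smooth. We denote by $B^s$ the open set over which $f$ is smooth. We denote by $B^\circ\supset B^s$ the open set of points whose fibre contains at least one point where $f$ is smooth. We put $T=f_*T_{X/B}$, where $T_{X/B}$ is the kernel of $T_X\to f^*T_B$.

\begin{dfn}
{\rm The fibration $f$ is {\em tame} if $B$ is smooth and $B\setminus B^\circ$ has codimension at least $2$.}
\end{dfn}

\begin{rem}
{\rm A fibration with a section $\sigma$ is tame. Indeed, $\sigma f$ is a holomorphic retraction of a manifold, so its image $\sigma(B)\cong B$ is smooth, and $df$ is surjective along $\sigma(B)$. If $B$ is smooth, a rational section suffices, because it is defined in codimension one.}
\end{rem}

\begin{theo} {\rm \cite{kol1,kol2}}
The sheaves $R^i\cong R^if_*\omega_X$ are torsion free and $Rf_*\OO_X\cong\bigoplus_iR^i[-i]$. If $B$ is smooth, then the trace $R^df_*\omega_X\to\omega_B$ is an isomorphism.
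\label{kollar}
\end{theo}

The following consequence is well known.

\begin{coro}
If $B$ is smooth, then all $R^i$ are locally free.
\label{free}
\end{coro}

\pf By Grothendieck duality and \ref{kollar}, every sheaf ${\mathcal E}xt^j(R^i,\omega_B)$ is a direct summand of some $R^kf_*\omega_X$, hence torsion free. For $j>0$ it is also a torsion sheaf, so it vanishes. \epf

We also need the standard consequences of Yau's theorem and Bochner's principle (see \cite{beau}).

\begin{theo}
Let $F$ be a smooth projective variety with trivial canonical bundle. Every K\"ahler class on $F$ contains a Ricci-flat metric, and all holomorphic forms and vector fields are parallel for this metric. In particular, $H^0(T_F)$ and $H^0(\Omega^1_F)$ are dual to each other, ${\rm Aut}^0(F)$ is an abelian variety, and ${\rm Aut}^0(F)\to{\rm Alb}(F)$ is an isogeny.
\label{yau}
\end{theo}

Thus over $B^s$ the sheaf $T$ is a vector bundle of rank $q$, and its dual is $f_*\Omega^1_{X/B}$. One has $q\le d$, with equality exactly for abelian $f$. Moreover $q\ne d-1$: contracting the volume form of $F$ with $d-1$ independent vector fields gives a nonzero $1$-form which annihilates all of them.

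\section{Vertical vector fields and forms}

In this section $B$ is smooth.

\begin{prop}
The sheaf $T$ is locally free on $B^\circ$. If $f$ is smooth at $x$, then evaluation at $x$ embeds the fibre of $T$ at $f(x)$ into the tangent space $T_{X,x}$.
\label{fields}
\end{prop}

\pf The statement is local in the \'etale topology of $B$. So we may assume that $B$ is affine and that $f$ has a section $\sigma$ through $x$. We may also assume that $\sigma(B)$ lies in an open set $U\subset X$ on which $f$ is smooth and $T_{U/B}$ is free.

Let $X_K$ be the generic fibre, $A={\rm Aut}^0(X_K)$, and let ${\rm alb}:X_K\to{\rm Alb}(X_K)$ send $\sigma$ to $0$. By \ref{yau}, the map $a\mapsto{\rm alb}(a\cdot\sigma)$ is an isogeny. Composing ${\rm alb}$ with an isogeny in the opposite direction, we obtain a morphism $\tau:X_K\to A$ and an integer $k>0$ with
\[ \tau(a\cdot\sigma)=ka\qquad(a\in A). \]

The variety $Y=U\times_BX$ is smooth and irreducible. It is projective over $U$ and has trivial canonical bundle. Hence the birational map
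\[ \varphi:Y\dashrightarrow Y,\qquad \varphi(u,y)=(u,\tau(u)\cdot y), \]
which commutes with the projection to $U$, is an isomorphism in codimension one \cite[3.52]{km}.

Let $\partial$ be an element of a basis of $T_{U/B}$. Then $(\partial,0)$ is a vector field on $Y$. The field $\varphi_*(\partial,0)$ is regular in codimension one, and therefore regular on $Y$. Take its component along the second factor and restrict it to $\sigma(B)\times_BX\cong X$. This is a regular vertical vector field on $X$. On $X_K$ it is the element $d\tau(\partial|_\sigma)$ of ${\rm Lie}\,A$. We have therefore extended $d\tau$ to a homomorphism
\[ \sigma^*T_{U/B}\longrightarrow T . \]
Its composition with the evaluation $T\to\sigma^*T_{U/B}$ is multiplication by $k$ on $T$, because this holds generically and $T$ is torsion free. So evaluation identifies $T$ with a direct summand of the vector bundle $\sigma^*T_{U/B}$. \epf

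\begin{rem}
{\rm This is an infinitesimal form of the familiar principle that translations of the generic fibre act on a minimal model in codimension one; compare \cite{kol3}.}
\end{rem}

Over $B^s$, a section $\alpha$ of $\Lambda^iT^\vee$ is a relative $i$-form. For a section $\eta$ of $\omega_B$, the product $f^*\eta\wedge\alpha$ is a well defined holomorphic $(b+i)$-form.

\begin{prop}
The map $\alpha\otimes\eta\mapsto f^*\eta\wedge\alpha$ extends over $B^\circ$ to a homomorphism
\[ \Lambda^iT^\vee\otimes\omega_B\longrightarrow f_*\Omega_X^{b+i}. \]
\label{forms}
\end{prop}

\pf Let $f$ be smooth at $x$. Choose a small polydisc $D\subset B^\circ$ around $f(x)$ with coordinates $z$ and volume form $dz$. Choose a neighbourhood $D\times D'$ of $x$ on which $f$ is the projection. By \ref{fields}, we may choose a basis of $T$ near the closure of $D$ whose elements are linearly independent at every point of the closure of $D\times D'$. We consider sections $v$ of $\Lambda^iT$ and $\alpha$ of $\Lambda^iT^\vee$ with constant coefficients in this basis, and write $|v|$, $|\alpha|$ for the Euclidean norms of the coefficients.

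For $z\in D\cap B^s$, write $\Omega=f^*dz\wedge\Omega_z$ along the fibre $F_z$. For a holomorphic $p$-form $\beta$ on $F_z$ put
\[ \|\beta\|^2=\int_{F_z}(\sqrt{-1})^{p^2}\beta\wedge\overline\beta\wedge\kappa^{d-p}. \]
The integrand is a positive constant times $|\beta|_\kappa^2\,\kappa^d$. Integrating only over $\{z\}\times D'$, we obtain a lower bound for the contraction $\iota_v\Omega_z$:
\begin{equation}
\|\iota_v\Omega_z\|\ge c_1|v|. \label{low}
\end{equation}
Here and below $c_1,c_2,c_3$ are positive constants independent of $z$.

The number $\|\beta\|$ depends only on the class of $\kappa|_{F_z}$. So we can compute it with the Ricci-flat metric in this class. By \ref{yau}, the pointwise norms $|\beta|_z$, $|v|_z$, $|\alpha|_z$ for this metric are constant on $F_z$. Since the volume of $F_z$ is independent of $z$, the ratio $\|\beta\|/|\beta|_z$ depends only on $p$. As $\Omega_z$ has top degree, $|\iota_v\Omega_z|_z=|v|_z|\Omega_z|_z$. Thus (\ref{low}) gives
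\[ |v|_z\,\|\Omega_z\|\ge c_2|v|\qquad\mbox{for all }v. \]
The norms $|\cdot|_z$ on $\Lambda^iH^0(T_{F_z})$ and $\Lambda^iH^0(\Omega^1_{F_z})$ are dual to each other. It follows that
\[ \|\alpha|_{F_z}\|\le c_3|\alpha|\,\|\Omega_z\| . \]

By Fubini's theorem, the $L^2$-norm of $f^*dz\wedge\alpha$ on $f^{-1}(D\cap B^s)$ is at most a constant times the $L^2$-norm of $\Omega$, which is finite. A square integrable holomorphic form extends across a proper analytic subset. Hence $f^*dz\wedge\alpha$ is holomorphic on $f^{-1}(D)$. \epf

\section{Splitting principle for higher direct images}

\begin{theo}
Let $B$ be smooth and $0\le i\le q$. Then the cup product
\[ \Lambda^iN\longrightarrow R^i \]
has a left inverse over $B^\circ$. If $f$ is tame, it has a left inverse over $B$.
\label{split}
\end{theo}

\pf Contraction with the class of $\kappa$ in $H^1(X,\Omega^1_X)$ defines $u:T\to N$. Taking cup products we get $u_i:\Lambda^iT\to R^i$. On the other hand, \ref{forms} and multiplication by $\kappa^{d-i}$ give over $B^\circ$ a homomorphism
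\[ \Lambda^iT^\vee\otimes\omega_B\longrightarrow R^{d-i}f_*\omega_X . \]
By means of the pairing $R^i\otimes R^{d-i}f_*\omega_X\to R^df_*\omega_X\cong\omega_B$, it defines $w_i:R^i\to\Lambda^iT$ over $B^\circ$.

Let $z\in B^s$, $v=v_1\wedge\dots\wedge v_i\in\Lambda^iH^0(T_{F_z})$ and $\alpha\in\Lambda^iH^0(\Omega^1_{F_z})$. Up to a universal nonzero factor, the value of $\alpha$ on $w_iu_i(v)$ is
\[ \int_{F_z}\iota_{v_1}\kappa\wedge\dots\wedge\iota_{v_i}\kappa\wedge\alpha\wedge\kappa^{d-i}. \]
In a unitary frame one sees that the integrand is $c\,\alpha(v)\kappa^d$, where $c\ne0$ depends only on $i$ and $d$. The function $\alpha(v)$ is constant on $F_z$. So $w_iu_i$ is a nonzero constant multiple of the identity over $B^s$, and hence over $B^\circ$.

By \ref{free} and \ref{fields}, $T$ and $N$ are vector bundles of the same rank on $B^\circ$. The case $i=1$ therefore shows that $u$ is an isomorphism there. This proves the first statement. If $f$ is tame, the left inverse extends to $B$, since $R^i$ and $\Lambda^iN$ are locally free. \epf

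\begin{coro}
Let $f$ be tame. Then $H^j(B,\Lambda^iN)$ is a direct summand of $H^{i+j}(X,\OO_X)$. If $f$ is also abelian, then $R^i\cong\Lambda^iN$ for all $i$, $\det N\cong\omega_B$, and
\[ H^k(X,\OO_X)\cong\bigoplus_{i+j=k}H^j(B,\Lambda^iN). \]
\label{summand}
\end{coro}

\pf Combine \ref{split} and \ref{kollar}. For abelian $f$ the bundles $\Lambda^iN$ and $R^i$ have the same rank. \epf

\section{Irregularity of the fibres}

\begin{prop}
Let $N$ be a vector bundle of rank $q\ge b$ on a smooth projective variety $B$ of dimension $b$. Then the polynomial
\[ P(t)=\sum_{i=0}^q\chi(B,\Lambda^iN)(-t)^i \]
is divisible by $(1-t)^{q-b}$.
\label{poly}
\end{prop}

\pf Let $x_1,\dots,x_q$ be the Chern roots of $N$. By Riemann-Roch,
\[ P(t)=\int_B\prod_{k=1}^q\bigl((1-t)-t(e^{x_k}-1)\bigr)\,{\rm td}(B). \]
Products of more than $b$ of the factors $e^{x_k}-1$ contribute nothing. \epf

\begin{theo}
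Let $f:X\to B$ be a tame fibration of a Calabi-Yau manifold. Then one of the following holds:

{\rm (i)} $f$ is abelian and $q=d\le b+1$;

{\rm (ii)} $q\le b$ and $q\le d-2$.
\label{bound}
\end{theo}

\pf By \ref{summand}, $H^j(B,\Lambda^iN)=0$ for $0<i+j<n$.

Assume $q<d$, so that $q\le d-2$. Then $i+j\le q+b<n$ for all $i\le q$, $j\le b$. Hence $P(t)=1$, and \ref{poly} gives $q\le b$.

Assume $q=d$. Then $\Lambda^dN\cong\omega_B$, and $P(t)=1+(-1)^nt^d$. This polynomial has no multiple roots. By \ref{poly}, $d-b\le1$. \epf

\begin{rem}
{\rm For a toric variety $B$ and a sum $N^\vee$ of semi-ample line bundles, the numerical step in case (i) is due to Batyrev and Borisov, who derive it from the Koszul complex \cite[Corollary 3.5 and its proof]{bb}.}
\end{rem}

Fibre products in the manner of Schoen \cite{schoen} show that there are no further restrictions.

\begin{theo}
Let $b,d\ge1$ and $q\ge0$ satisfy $q=d\le b+1$ or $q\le\min(b,d-2)$. Then some Calabi-Yau manifold has a fibration with a section and with invariants $(b,d,q)$.
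\label{exist}
\end{theo}

\pf In the first case put $S=\PP^b$ and $r=d$, and choose $L_j=\OO(k_j)$ with $k_j\ge1$ and $k_1+\dots+k_r=b+1$. In the second case put $S=\PP^b\times\PP^{d-q-1}$, $r=q+1$, and
\[ L_1=\dots=L_q=\OO(1,0),\qquad L_r=\OO(b+1-q,\,d-q). \]
For $J\subset\{1,\dots,r\}$ write $L_J=\bigotimes_{j\in J}L_j$. In both cases $L_J^{-1}\cong\omega_S$ for the full set $J$, while $L_J^{-1}$ has no cohomology for proper nonempty $J$.

Let $W_j\to S$ be the Weierstrass fibration $y^2=x^3+a_jx+b_j$, where $a_j\in H^0(L_j^4)$ and $b_j\in H^0(L_j^6)$ are general. Put $X=W_1\times_S\dots\times_SW_r$. Each $W_j\to S$ is smooth along its zero section, and each $L_j$ is globally generated. So the total space of the family of all such $X$ is smooth, and the general $X$ is smooth. Since $\omega_{W_j/S}$ is the pullback of $L_j$, the canonical bundle of $X$ is trivial. By the K\"unneth formula,
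\[ H^k(X,\OO_X)=\bigoplus_JH^{k-|J|}(S,L_J^{-1}), \]
which vanishes for $0<k<\dim X$.

The map $X\to S$ has a section and $S$ is simply connected. So $\pi_1(X)$ is generated by the fundamental groups of the $r$ elliptic factors of a general fibre. The $j$-th factor lies in the restriction of $W_j$ to a general line in the direction of $\PP^b$. This is a simply connected elliptic surface, embedded in $X$ by the other zero sections. Hence $X$ is a Calabi-Yau manifold.

The projection $X\to\PP^b$ has a section. In the first case its general fibre is a product of $d$ elliptic curves. In the second case it is the product of $q$ elliptic curves and a Weierstrass fibration over $\PP^{d-q-1}$ of irregularity zero. \epf

\begin{exam}
{\rm Let $E$ be the elliptic curve with an action of $\mu_6$, and let $X=E^6/\mu_6$ for the diagonal action. Then $X$ has Gorenstein canonical singularities and trivial canonical class, and $H^i(X,\OO_X)=0$ for $0<i<6$. The first projection $X\to E/\mu_6\cong\PP^1$ has a section and general fibre $E^5$. So the smoothness of $X$ is essential in \ref{bound}.}
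\label{sing}
\end{exam}

\section{Abelian fibrations over $\PP^1$}

Let $f:X\to\PP^1$ be an abelian fibration of a Calabi-Yau manifold, not necessarily tame. Let $t$ be a local coordinate at $p\in\PP^1$, and let $\Gamma$ be the monodromy around $p$ on $H^1(F,\ZZ)$.

\begin{prop}
If $p\notin B^\circ$, then the multiplicities of the components of $f^{-1}(p)$ have a common divisor greater than $1$, and $1$ is an eigenvalue of $\Gamma$.
\label{bad}
\end{prop}

\pf Put $K=\CC((t))$. Then $X_K$ is a torsor under an abelian variety $A$. It is nontrivial, since a $K$-point would give a formal section, along which $f$ is smooth.

A component of multiplicity $\mu$ gives a point of $X_K$ of degree $\mu$, so $\mu$ kills the class of $X_K$ in $H^1(K,A)$. This proves the first statement.

The torsion group $H^1(K,A)$ is a quotient of $H^1(K,A_{\rm tors})$. The latter is the group of coinvariants of the monodromy on $H_1(F,{\bf Q}/\ZZ)$, and it vanishes if $1$ is not an eigenvalue of $\Gamma$. \epf

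\begin{prop}
Let $K_p\subset\Lambda^2N_p$ be the kernel of the cup product $\Lambda^2N\to R^2$ on the fibres at $p$. Then the determinant of the cup product vanishes at $p$ to order $\dim K_p$. Moreover $K_p=0$ for $p\in B^\circ$, and $K_p\subset\Lambda^2H_p$ for some hyperplane $H_p\subset N_p$ in any case.
\label{kernel}
\end{prop}

\pf We use the description of $R^i$ by canonical extensions \cite[Theorem 2.6]{kol2}. Choose $m$ such that $\Gamma^m$ is unipotent, and put $t=s^m$. Let $\mathcal H$ be the canonical extension to the $s$-disc of the variation of Hodge structure $H^1$, and let ${\mathcal G}={\mathcal H}/F^1$. The group $\mu_m$ acts on $\mathcal G$, and near $p$ one has
\[ R^i=(\Lambda^i{\mathcal G})^{\mu_m}. \]

Choose a basis $e_1,\dots,e_d$ of $\mathcal G$ consisting of eigenvectors. There are integers $0\le a_k<m$ such that the elements $\nu_k=s^{a_k}e_k$ form a basis of $N$. A basis of $R^2$ consists of the products $\nu_k\nu_l$ with $a_k+a_l<m$ and the elements $t^{-1}\nu_k\nu_l$ with $a_k+a_l\ge m$, where $k<l$. So $K_p$ is spanned by the $\nu_k\wedge\nu_l$ with $a_k+a_l\ge m$, and its dimension is the order of the determinant.

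If $p\in B^\circ$, then $K_p=0$ by \ref{split}. Otherwise $\Gamma$ has eigenvalue $1$ by \ref{bad}, so $\mu_m$ has a nonzero invariant vector in the fibre of $\mathcal H$ at $s=0$. The polarization identifies $F^1$ with ${\mathcal G}^\vee$. Hence there is also such a vector in the fibre of $\mathcal G$, and we may assume $a_1=0$. We take for $H_p$ the span of $\nu_2,\dots,\nu_d$. \epf

\begin{theo}
A Calabi-Yau manifold of dimension $n\ge4$ has no abelian fibration over a curve.
\label{curve}
\end{theo}

\pf Suppose that $f$ is such a fibration. Its base is $\PP^1$, since $H^1(X,\OO_X)=0$. We also have $H^2(X,\OO_X)=H^3(X,\OO_X)=0$. By \ref{kollar}, the bundles $N$ and $R^2$ have no cohomology. Therefore
\[ N\cong V\otimes\OO(-1),\qquad R^2\cong V'\otimes\OO(-1), \]
with $\dim V=d$ and $\dim V'=\binom d2$. The cup product is thus a pencil of linear maps $\Lambda^2V\to V'$ whose general member is invertible. Its determinant has degree $\binom d2$.

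If $f$ had three multiple fibres, then $\pi_1(X)$ would surject onto a triangle group, which is nontrivial. By \ref{bad} we may therefore assume that $\PP^1\setminus B^\circ\subset\{0,\infty\}$. Then \ref{kernel} gives $\dim K_0+\dim K_\infty=\binom d2$. A vector in $K_0\cap K_\infty$ is killed by the whole pencil, so it is zero. Consequently
\[ \Lambda^2V=K_0\oplus K_\infty\subset\Lambda^2H_0+\Lambda^2H_\infty . \]
Choose a nonzero element of $\Lambda^2V^\vee$ which is divisible by the equation of $H_0$ and by the equation of $H_\infty$. It vanishes on the right hand side. This is a contradiction. \epf

\begin{coro}
The inequality {\rm (\ref{ab})} holds for every abelian fibration of a Calabi-Yau manifold of dimension at most $5$.
\end{coro}

\section{Fibrations by Prym varieties}

The abelian fibres in \ref{exist} are products of elliptic curves. We now construct fibrations of another kind with $d=b+1$.

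Let $C$ be a smooth projective curve of genus $\gamma\ge3$. Let $\xi$ and $M$ be line bundles on $C$ of degrees $1$ and $m\ge2\gamma-1$. Put
\[ A=H^0(C,M^2),\qquad a=\dim A=2m+1-\gamma,\qquad d=m+\gamma-1 . \]
Let $\MM$ be the moduli space of stable pairs $(E,\phi)$, where $E$ has rank $2$ and determinant $\xi$, and $\phi\in H^0({\rm End}_0E\otimes M)$. It is quasi-projective, and $h=\det\phi:\MM\to A$ is proper \cite{nitsure}. Deformations of $(E,\phi)$ are governed by the complex
\begin{equation}
{\rm ad}\,\phi:\ {\rm End}_0E\longrightarrow{\rm End}_0E\otimes M . \label{def}
\end{equation}
By stability, Serre duality and $m>2\gamma-2$, it has hypercohomology only in degree $1$. So $\MM$ is smooth of pure dimension $3m=a+d$.

Let $\mathcal S$ be the moduli space of stable bundles of rank $2$ and determinant $\xi$. It is simply connected, $b_2({\mathcal S})=1$, and the intermediate Jacobian of $H^3({\mathcal S})$ is the Jacobian of $C$ \cite{newstead,mn}. The pairs with $E$ stable form an open set $\MM'\subset\MM$, which is a vector bundle over $\mathcal S$. The next statement follows by Hitchin's method \cite{hitchin}.

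\begin{prop}
The complement of $\MM'$ has codimension at least $\gamma$, and all fibres of $h$ have pure dimension $d$.
\label{higgs}
\end{prop}

\pf Let $\lambda\in\CC^*$ act by $\phi\mapsto\lambda\phi$. A fixed point either lies in ${\mathcal S}=\{\phi=0\}$, or has the form $E=L\oplus L'$, $\phi:L\to L'\otimes M$, with $e=\deg L-\deg L'>0$. In the second case (\ref{def}) splits according to weights. The part of weight zero is $\OO\to L^{-1}L'M$, and contributes $m-e$ to the dimension of the tangent space. The part of negative weight contributes $h^1(L^{-1}L')=e+\gamma-1$. Along $\mathcal S$ there are no negative weights.

Since $h$ is proper, every point has a limit as $\lambda\to0$. The points with limit in $\mathcal S$ form $\MM'$. By the Bia{\l}ynicki-Birula decomposition, the other points form strata of codimension $e+\gamma-1\ge\gamma$.

Every point of $h^{-1}(0)$ has a limit as $\lambda\to\infty$. So $h^{-1}(0)$ is covered by $\mathcal S$, of dimension $3\gamma-3<d$, and by strata of dimension $(m-e)+(e+\gamma-1)=d$. By semicontinuity and homogeneity, no fibre has dimension greater than $d=\dim\MM-a$. \epf

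Put $B=\PP^{d-1}$ and $\MM_B=(\MM\times(\CC^d\setminus0))/\CC^*$. This is a bundle over $B$ with fibre $\MM$, on which $h$ is a section of $A\otimes\OO_B(2)$. For a general $Q\in A\otimes H^0(\OO_B(2))$ define
\[ X=\{h=Q\}\subset\MM_B,\qquad f:X\to B . \]

\begin{theo}
The variety $X$ is a Calabi-Yau manifold of dimension $2d-1$ and Picard number $2$. The intermediate Jacobian of $H^3(X)$ is the Jacobian of $C$. The fibration $f$ is tame, and its general fibre is the Prym variety of a double cover of $C$ with $2m$ branch points.
\end{theo}

\pf {\bf Step 1: topology.} The variety $X$ is the preimage of a general linear subspace of codimension $a$ under
\[ \MM_B\to\PP(A\oplus{\rm Sym}^2\CC^d),\qquad (y,t)\mapsto(h(y):t^2). \]
So it is smooth of dimension $2d-1$. It is projective because $h$ is proper.

We use the following case of \cite[Part II, 1.2]{gm}. Let $Z$ be a smooth connected variety with a morphism to a projective space whose nonempty fibres have dimension $k$. Let $Z'$ be the preimage of a general linear subspace of codimension $c\le\dim Z-k$. Then the pair $(Z,Z')$ is $(\dim Z-k-c)$-connected.

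By \ref{higgs}, this shows that $(\MM_B,X)$ is $(d-1)$-connected, and $d\ge7$. Outside a closed set of codimension at least $3$, the variety $\MM_B$ is a vector bundle over ${\mathcal S}\times B$. Hence $X$ is connected and simply connected, and $H^i(X,\ZZ)\cong H^i({\mathcal S}\times B,\ZZ)$ as Hodge structures for $i\le3$.

{\bf Step 2: the canonical class.} Let $\mathcal A$ be the universal bundle ${\rm End}_0E$ on $\MM_B\times C$, and let $\pi$ be the first projection. The universal $\phi$ is a section of ${\mathcal A}\otimes M\otimes\OO_B(1)$. By (\ref{def}), the class of $T_{\MM_B/B}$ in $K$-theory is
\[ R\pi_*({\mathcal A}\otimes M)\otimes\OO_B(1)-R\pi_*{\mathcal A}. \]
Since $\det{\mathcal A}$ is trivial, twisting $\mathcal A$ by a point of $C$ does not change the determinant of cohomology. So $\det T_{\MM_B/B}=\OO_B(3(m+1-\gamma))$. By adjunction,
\[ \det T_X=f^*\OO_B\bigl(3(m+1-\gamma)+d-2a\bigr)=\OO_X . \]

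{\bf Step 3: the fibres.} The spectral curve $y^2+s=0$ of $s\in A$ is integral unless $-s$ is the square of a section of $M$. This excludes a cone of codimension $m$ in $A$, and hence a subset of codimension at least $2$ in $B$. For an integral spectral curve, $h^{-1}(s)$ parametrizes the torsion free sheaves of rank one whose direct image has determinant $\xi$ \cite{bnr}. For general $s$ this is a translate of the Prym variety. For every integral spectral curve it contains line bundles, and for these $\phi$ vanishes nowhere. At such a point the sequence
\[ 0\to M^{-1}\xrightarrow{\ \phi\ }{\rm End}_0E\to{\rm End}_0E\otimes M\to M^2\to0 \]
is exact. So $dh$ is surjective there, with kernel $H^1(C,M^{-1})$ of dimension $d$. Thus $f$ is a tame abelian fibration.

{\bf Step 4: the cohomology of $\OO_X$.} Multiplication by the universal $\phi$ gives vertical vector fields, that is, a homomorphism $H^1(C,M^{-1})\otimes\OO_B(-1)\to T$. By Step 3 it is generically bijective. So is its composition with $u:T\to N$. By \ref{summand}, $\det N\cong\omega_B=\OO_B(-d)$. Hence this composition is an isomorphism $\OO_B(-1)^{\oplus d}\cong N$. The bundles $\OO_B(-i)$ with $0<i<d$ have no cohomology. By \ref{summand} again, $H^k(X,\OO_X)=0$ for $0<k<2d-1$. \epf

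\end{document}
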